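\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}

\newcommand{\Ot}{\tilde O}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\len}{\mathsf{len}}

\title{A Fully Dynamic Planar Distance Oracle\\ Below the $n^{2/3}$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-0.5in}

\begin{abstract}
We give a deterministic data structure that maintains an $n$-vertex directed planar graph with real edge lengths under arbitrary planarity-preserving edge insertions and deletions. It reports exact distances in $\Ot(n^{7/11})$ time, and its amortized update time is also $\Ot(n^{7/11})$. For weighted graphs, this is the first polynomial improvement of the $\Ot(n^{2/3})$ bound of Fakcharoenphol and Rao [FOCS'01]. Even for reachability, the best previous bound in this model was a randomized $O(n^{0.664})$.

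The key ingredient is a decremental dense distance graph. In a planar graph with $r$ vertices, we maintain $\Ot(1)$-time access to the distances among $O(\sqrt r)$ vertices on a constant number of faces, in $\Ot(r^{7/8})$ amortized time per deletion. Previously, these distances were recomputed from scratch in $\Ot(r)$ time.
\end{abstract}

\section{Introduction}

\emph{How fast can exact distances be reported in a planar graph that keeps changing?} For a graph that does not change, the answer is now known up to lower order factors. Almost linear space suffices for $\Ot(1)$ query time~\cite{JACM}. Boneh, Golan, Mozes, Prigan, and Weimann~\cite{BGMPW} reduced the time to construct an oracle with $\Ot(1)$ query time to $\Ot(n^{4/3})$ in undirected graphs, and Mozes and Prigan~\cite{MP} then reached $n^{1+o(1)}$ in directed graphs. None of this progress changed the exponent of the dynamic problem, which has stood at $2/3$ since 2001. We lower it to $7/11<0.637$.

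A \emph{fully dynamic distance oracle} maintains a weighted directed graph $G$ on $n$ vertices under edge insertions and deletions, and reports the current distance $\dist(u,v)$ for any two vertices. Changing a length is a deletion followed by an insertion. The operations arrive online. We are promised that $G$ always remains planar and has no negative cycle, but the insertions need not respect any fixed embedding.

\medskip\noindent
{\bf The history of dynamic planar distance oracles.}
In 1993, Subramanian~\cite{Sub} obtained $\Ot(n^{2/3})$ time per operation for reachability. In FOCS 2001, Fakcharoenphol and Rao~\cite{FR} obtained the same bound for exact distances. Subsequent work removed logarithmic factors and allowed negative lengths and more general updates~\cite{Klein,INSW,KMNS,GK,CK}. The Voronoi diagrams of~\cite{BGMPW}, plugged into the oracle of~\cite{CK}, make queries from one source take $\Ot(1)$ time, but an update still takes $\Ot(n^{2/3})$. In FOCS 2016, Abboud and Dahlgaard~\cite{AD} showed that $O(n^{1/2-\varepsilon})$ time per operation would imply a truly subcubic algorithm for all-pairs shortest paths.

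Faster algorithms are known for relaxations of the problem. Approximate distances in undirected graphs can be maintained in $n^{o(1)}$ time~\cite{FGPP}, and reachability under a fixed embedding in $\Ot(\sqrt n)$ time~\cite{DS}. In SODA 2022, Das, Probst Gutenberg, and Wulff-Nilsen~\cite{DPW} obtained $\Ot(\sqrt n)$ time for exact distances under length changes, provided that the changes are known in advance or are all decreases. Most recently, Karczmarz and W{\l}odarczyk~\cite{KW} broke the $n^{2/3}$ barrier for reachability in the general model, with a Monte Carlo algorithm that takes $O(n^{0.664})$ amortized time.

\medskip\noindent
{\bf Dense distance graphs.}
The exponent $2/3$ arises as follows. The graph is divided into $O(n/r)$ pieces, each with $O(r)$ vertices and $O(\sqrt r)$ boundary vertices. Each piece stores its \emph{dense distance graph}, the table of distances among its boundary vertices. A query runs Dijkstra's algorithm on these tables, which takes only $\Ot(n/\sqrt r)$ time because they decompose into Monge matrices. An update recomputes one table in $\Ot(r)$ time. Das et al.~\cite{DPW} asked whether a dense distance graph can be maintained in sublinear time, and identified online length \emph{increases} as the missing case.

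\medskip\noindent
{\bf Our results and techniques.}
We maintain a dense distance graph under online deletions in $\Ot(r^{7/8})$ amortized time, after $\Ot(r^{9/8})$ preprocessing (Lemma~\ref{lem:decremental}). This leads to a deterministic fully dynamic oracle with $\Ot(n^{7/11})$ amortized update time and $\Ot(n^{7/11})$ worst-case query time (Theorem~\ref{thm:main}). For nonnegative lengths and any $0\le\delta\le 7/9$, we obtain update time $\Ot(n^{\delta})$ with query time $\Ot(n^{1-4\delta/7})$, where previously the query time was $\Ot(n^{1-\delta/2})$.

Call the boundary vertices on one face of a piece the \emph{sources}. We cut the piece into subpieces, and maintain the distance from every source to every \emph{portal}, that is, every boundary vertex of a subpiece. It is natural to repair only the distances that change, as in~\cite{RR}. This alone fails, since every deletion may change nearly all of them. However, a deletion changes many distances only if many shortest paths share an edge, and such paths are cheap to represent.

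To exploit this, we cut the cyclic sequence of sources into \emph{arcs}. Suppose that the shortest paths from the two ends of an arc to a portal $x$ merge at a vertex $z$. Except for $O(1)$ arcs per portal, every source of the arc then reaches $x$ through $z$. The portals with the same $z$ form a \emph{class}, and the distances from the arc to the class are determined by one row and one column of the table. The crucial point is that \emph{a deleted edge damages only one class per arc, plus $O(1)$ arcs per portal}. We therefore store small classes explicitly, and describe large classes by a few rows and columns that are recomputed after each deletion. When a large class breaks into small ones we must compute many distances. These then stay stored, and many deletions are needed to destroy them again. This is Section~\ref{sec:decremental}.

Inserted edges are kept outside the pieces, as in~\cite{Sub,KS}. Their endpoints do not lie on few faces, so the usual Monge decomposition does not apply to them. In Section~\ref{sec:sketch} we show that the distances between $O(k^2)$ vertices of a face and $k$ \emph{arbitrary} vertices still decompose into Monge matrices with $\Ot(k^2)$ rows and columns in total. Section~\ref{sec:oracle} assembles the oracle.

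Several ingredients have precedents. The sources that use an edge on their way to a vertex form an interval, a fact underlying the multiple-source shortest paths (MSSP) algorithm of Klein~\cite{Klein}. Sharing the paths that are common to two extreme sources is the basis of the static MSSP algorithm of Das et al.~\cite{DKPW}. Treating heavily used vertices separately, so that a deletion destroys few stored paths, is in the spirit of the congestion technique for general graphs~\cite{PW}.

We do not reach $\Ot(\sqrt n)$ time. Also, our update bound is amortized and our preprocessing takes $\Ot(n^{12/11})$ time, whereas the $\Ot(n^{2/3})$ bound holds in the worst case after near-linear preprocessing.

\section{Preliminaries}\label{sec:prelim}

Until the end of Section~\ref{sec:oracle}, all lengths are nonnegative.

\medskip\noindent
{\bf Normalized graphs.}
We allow lengths to be vectors with $O(1)$ coordinates, compared lexicographically. This is harmless, as every algorithm we use only adds, subtracts, and compares lengths. An ordinary edge of length $\ell$ starts with the coordinates $(0,\ell)$, and an \emph{infinite} edge has first coordinate $1$. We \emph{delete} an edge by making it infinite, so deletions do not affect the embedding.

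A plane directed graph is \emph{normalized} if it is connected, every vertex has at most three neighbors, neighbors are joined by one edge in each direction, lengths are positive, and shortest paths are unique in every subgraph, also after deletions. We write $R_{u,v}$ for the shortest $u$-to-$v$ path. By uniqueness, two shortest paths to the same vertex coincide from their first common vertex on.

Any plane graph can be normalized in linear time, preserving distances in the first two coordinates whenever they are finite. Join its components by infinite edges, add the missing reverse edges as infinite edges, and expand each vertex of high degree into a path of zero-length edges. None of this splits a face, and a vertex on a given face can be represented by a copy on that face. Then break ties as in~\cite{EFL}. The third coordinate of every edge is $1$. The fourth changes sign when the edge is reversed, and its sum along a counterclockwise simple cycle is the number of enclosed faces. Two tied shortest paths would contain two tied subpaths that form a simple cycle, which the fourth coordinate forbids.

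\medskip\noindent
{\bf Divisions.}
A \emph{piece} is an edge-induced subgraph $P$. Its \emph{boundary} $\partial P$ consists of its vertices that are incident to edges outside $P$.

\begin{lemma}[\cite{KMS}]\label{lem:division}
Given a triangulated plane graph with $n$ vertices, one can compute in $\Ot(n)$ time a binary tree of pieces of depth $O(\log n)$. The root is the whole graph, the children of a piece partition its edges, the leaves have constant size, and the boundary of every piece lies on $O(1)$ of its faces. For every $r\le n$, some $O(n/r)$ pieces of the tree (an \emph{$r$-division}) partition the edges, and these pieces and their descendants each have $O(r)$ vertices and $O(\sqrt r)$ boundary vertices.
\end{lemma}

In~\cite{KMS} the edges of a separator belong to both children, and we assign them to one. The bound for descendants holds because piece sizes drop by a constant factor every three levels, so the separator sizes form a geometric sum. To apply the lemma to other plane graphs, we triangulate them with dummy edges.

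\medskip\noindent
{\bf Static oracles.}
We use the oracle of~\cite{FR}, and MSSP~\cite{Klein} with lowest common ancestor queries (see~\cite{LP,JACM}), applied both to the graph and to its reverse.

\begin{lemma}\label{lem:static}
A normalized graph with $m$ vertices and $O(1)$ designated faces can be preprocessed in $\Ot(m)$ time to support the following queries.
\begin{enumerate}
\item For any vertices $y,y'$, report $\dist(y,y')$ in $\Ot(\sqrt m)$ time.
\item For $x$ on a designated face and any $y,y'$, report $\dist(x,y)$, $\dist(y,x)$, and the first common vertex of $R_{y,x}$ and $R_{y',x}$ in $\Ot(1)$ time.
\end{enumerate}
\end{lemma}

\noindent
{\bf Monge blocks.}
A \emph{block} is a matrix $M$ whose rows and columns are indexed by two ordered lists of vertices, whose entries can be retrieved in $\Ot(1)$ time, and which satisfies
\[
M(y,x)+M(y',x')\le M(y,x')+M(y',x)\qquad\text{for all } y<y' \text{ and } x<x'.
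\]
Its \emph{size} is the number of rows plus the number of columns. The inequality survives transposing, taking submatrices, adding constants to rows and columns, and dropping trailing coordinates of the lengths. We view a family of blocks as a graph with an edge $yx$ of length $M(y,x)$ for each entry. The next lemma is FR-Dijkstra~\cite{FR}, with the range minimum structure of~\cite{KMNS}.

\begin{lemma}[\cite{FR,KMNS}]\label{lem:fr}
Given blocks of total size $S$ with nonnegative entries, and initial labels $\lambda(\cdot)$ on some vertices, one can compute $\min_y\{\lambda(y)+\dist(y,x)\}$ for all vertices $x$, with a corresponding shortest path forest, in $\Ot(S)$ time.
\end{lemma}

The next two lemmas are variants of standard facts (see~\cite{OvL} and~\cite{FR,KMNS}, respectively). We prove them in Appendices~\ref{app:envelope} and~\ref{app:faces}.

\begin{lemma}[Envelope]\label{lem:envelope}
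For a block $M$, one can maintain an initially empty set of \emph{active} rows $y$ with offsets $\omega(y)$, so that each of the following takes $\Ot(1)$ time: initializing, activating a row, deactivating a row, and reporting $\min_{y\text{ active}}\{\omega(y)+M(y,x)\}$ for a column $x$.
\end{lemma}

\begin{lemma}\label{lem:faces}
Let $D$ be a set of vertices on $O(1)$ faces of a normalized graph. In linear time, one can append to the lengths $O(1)$ coordinates that depend only on the embedding, such that the following holds. Given $\Ot(1)$-time access to the $D\times D$ distance matrix, one can partition it into blocks in $\Ot(|D|)$ time, with every vertex appearing in $\Ot(1)$ blocks.
\end{lemma}

\section{Maintaining Boundary Distances under Deletions}\label{sec:decremental}

Throughout, $r$ exceeds a sufficiently large constant and $k=\lceil r^{1/4}\rceil$. This section proves the following lemma.

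\begin{lemma}\label{lem:decremental}
Let $H$ be a normalized graph with $O(r)$ vertices, and let $D$ be a set of $O(\sqrt r)$ vertices on $O(1)$ faces of $H$. There is a deterministic data structure of size $\Ot(r^{9/8})$ whose construction, together with any online sequence of $T$ edge deletions, takes $\Ot(r^{9/8}+T\cdot r^{7/8})$ time. Between deletions, it supports the following queries.
\begin{enumerate}
\item For $u,v\in D$, report $\dist(u,v)$ in $\Ot(1)$ time.
\item For any vertex $v$ and any set $W$ of $O(k)$ vertices, report all distances from $v$ to $D\cup W$ and from $D\cup W$ to $v$ in $\Ot(r^{5/8})$ time.
\end{enumerate}
\end{lemma}

\subsection{Definitions and data structures}

\noindent
{\bf Subpieces and portals.}
Attach a dummy path with $\lceil k^{3/2}\rceil$ vertices to every vertex of $D$. The graph still has $O(k^4)$ vertices. Take a $k^3$-division of its underlying undirected graph, discard everything dummy, and call the connected components of the resulting pieces \emph{subpieces}. (If the graph has fewer than $k^3$ vertices, $H$ is the only subpiece.) A \emph{portal} is a vertex that is in $D$ or in more than one subpiece. The number of portals is at most some $N=\Theta(k^{5/2})$. Note that
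\[
N=\Theta(r^{5/8}),\qquad kN=\Theta(r^{7/8}),\qquad k^2N=\Theta(r^{9/8}).
\]

Every subpiece is normalized and has $O(k^3)$ vertices, and its portals lie on $O(1)$ of its faces. It has $O(k^{3/2})$ portals. Indeed, if a piece of the division contains a vertex of $D$, then it either contains the entire dummy path of that vertex or has a boundary vertex on that path, and each case occurs $O(k^{3/2})$ times.

For every subpiece we keep the oracles of Lemma~\ref{lem:static}. We also keep the blocks of Lemma~\ref{lem:faces} for the distances, inside the subpiece, among its portals. The coordinates appended for this purpose are dropped once the blocks are known. Building all this takes $\Ot(r)$ time in total, and rebuilding one subpiece takes $\Ot(k^3)$ time. Let $\Gamma$ be the union of all these blocks. Distances between portals are the same in $\Gamma$ and in $H$. A vertex is in at most three subpieces, so \emph{every portal appears in $\Ot(1)$ blocks of $\Gamma$}.

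\begin{claim}\label{clm:sweep}
For any vertex $v$, the distances from $v$ to all portals can be computed in $\Ot(N)$ time. The distance from $v$ to any other vertex $w$ can then be computed in $\Ot(k^{3/2})$ time. The same holds for distances to $v$.
\end{claim}
\begin{proof}
Label each portal of a subpiece containing $v$ by its distance from $v$ in that subpiece, and apply Lemma~\ref{lem:fr} to $\Gamma$. A non-portal $w$ belongs to a single subpiece $Q$. Its distance is the minimum of $\dist(v,y)+\dist_Q(y,w)$ over the portals $y$ of $Q$ and, if $v\in Q$, of $\dist_Q(v,w)$.
\end{proof}

This gives the second query of Lemma~\ref{lem:decremental}. For the first, assign every vertex of $D$ to one corner of one of the $O(1)$ faces, and treat each face separately. Fix such a face, and call its assigned vertices, in cyclic order, the \emph{sources}. We will maintain $\dist(i,x)$ for every source $i$ and every portal $x$. If there are at most $k$ sources, we recompute these values after each deletion in $\Ot(kN)$ time. So assume that there are more.

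\medskip\noindent
{\bf Arcs.}
Choose $k$ evenly spaced sources as \emph{samples}. An \emph{arc} consists of two consecutive samples, its \emph{endpoints}, and the sources between them. There are $k$ arcs, each with $O(k)$ sources.

A function $g$ on the sources is \emph{unimodal} if, for every $c$, the set $\{i: g(i)\ge c\}$ is a (possibly empty) cyclic interval. The same then holds with $>$, $\le$, or $<$ in place of $\ge$. It follows that $g$ is monotone along each of the two ways around the face from a maximizer to a minimizer. The next claim is a known crossing argument (compare~\cite{LiP,ZP}).

\begin{claim}\label{clm:unimodal}
For any vertices $x,x'$, the function $g(i)=\dist(i,x)-\dist(i,x')$ is unimodal. Consequently, the sources $i$ for which $R_{i,x}$ contains a given vertex, or a given edge, form a cyclic interval.
\end{claim}
\begin{proof}
Otherwise there are sources $i_1,i_2,i_3,i_4$ in cyclic order such that $g(i_1)$ and $g(i_3)$ both exceed $g(i_2)$ and $g(i_4)$. By planarity, the connected subgraphs $R_{i_2,x}\cup R_{i_4,x}$ and $R_{i_1,x'}\cup R_{i_3,x'}$ share a vertex. Say $R_{i,x}$ meets $R_{j,x'}$, where $i\in\{i_2,i_4\}$ and $j\in\{i_1,i_3\}$. Exchanging their suffixes gives $\dist(i,x')+\dist(j,x)\le\dist(i,x)+\dist(j,x')$. That is, $g(j)\le g(i)$, a contradiction.

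A vertex $z$ is on $R_{i,x}$ if and only if $\dist(i,x)-\dist(i,z)\ge\dist(z,x)$. An edge $uv$ is on $R_{i,x}$ if and only if $\dist(i,x)-\dist(i,u)\ge\len(uv)+\dist(v,x)$. Both conditions define cyclic intervals.
\end{proof}

We will need to locate the maximum of a unimodal function. Binary search does not work, because a narrow peak can hide inside a long plateau. We use two sums to expose such peaks. The \emph{moments} of $g$ on an arc $(i_0,\dots,i_q)$ are $\sum_j g(i_j)$ and $\sum_j j\cdot g(i_j)$. They are linear in $g$. (Integer multiples of lengths are computed by doubling.)

\begin{claim}\label{clm:peak}
Given $\Ot(1)$-time access to the values of a unimodal function $g$ and to its moments on every arc, one can find a maximizer and a minimizer of $g$ in $\Ot(k)$ time.
\end{claim}
\begin{proof}
By symmetry it suffices to find a maximizer. Let $c$ be the largest value at a sample. Call an arc \emph{suspicious} if it has an endpoint of value $c$ and $g$ is not constant on it. If the interval $\{g>c\}$ is nonempty, it lies in the interior of one arc, since it contains no sample. The interval $\{g\ge c\}$ contains it and also contains a sample, so it contains an endpoint of that arc. Hence that arc is suspicious, and it suffices to scan the samples and the suspicious arcs.

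At most two arcs have exactly one endpoint of value $c$. A suspicious arc with two such endpoints contains in its interior a point, and hence all, of $\{g>c\}$ or of $\{g<c\}$. So at most four arcs are suspicious.

It remains to test whether $h=g-c$ is identically zero on an arc, given that it vanishes at both endpoints. This is so if and only if both moments of $h$ vanish. Indeed, suppose that $h$ is not identically zero on the arc but sums to zero. Then $\{h>0\}$ and $\{h<0\}$ are two nonempty intervals inside the arc. Let $t$ be the last index of the earlier one. The nonzero terms of $\sum_j(j-t)h(i_j)$ all have the same sign, and there is at least one. Thus $\sum_j j\cdot h(i_j)\ne 0$.
\end{proof}

\subsection{Cells and classes}

\begin{definition}
A \emph{cell} is a pair $(B,x)$ of an arc and a portal. Let $a,b$ be the endpoints of $B$. The \emph{merge vertex} $\mu_B(x)$ is the first common vertex of $R_{a,x}$ and $R_{b,x}$. The cell is \emph{exceptional} if $B$ minimizes $\dist(\mu_B(x),x)$ among all arcs, and \emph{regular} otherwise. A \emph{class} of $B$ is a maximal set of portals $x$ whose cells $(B,x)$ are regular and have the same merge vertex.
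\end{definition}

A merge vertex is a vertex of $H$ and need not be a portal.

\begin{claim}\label{clm:regular}
Every portal has at most four exceptional cells. If $(B,x)$ is regular, then $R_{i,x}$ contains $\mu_B(x)$ for every $i\in B$.
\end{claim}
\begin{proof}
Let $z$ be the first vertex common to the paths from all the samples to $x$. Color each sample by the edge through which its path enters $z$, with a special color if the sample is $z$ itself. At least two and at most four colors occur. By Claim~\ref{clm:unimodal}, the samples of each color are consecutive, so between two and four arcs have endpoints of different colors. These arcs have merge vertex $z$. For every other arc, the two paths merge strictly before $z$. Hence the former are precisely the exceptional ones.

Now let $(B,x)$ be regular. Then $\mu_B(x)$ is strictly before $z$, so the path from some sample avoids it. The sources whose paths contain $\mu_B(x)$ thus form a cyclic interval that contains both endpoints of $B$ and misses a source outside $B$. Such an interval contains $B$.
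\end{proof}

By Claim~\ref{clm:regular}, if $x$ and $p$ are in the same class of an arc $B$ with endpoint $a$, then
\begin{equation}\label{eq:class}
\dist(i,x)=\dist(i,p)-\dist(a,p)+\dist(a,x)\qquad\text{for every } i\in B.
\end{equation}
A class is \emph{heavy} if it has more than $N/k$ portals. Every arc has at most $k$ heavy classes. The following claim collects everything that we recompute from scratch after a deletion.

\begin{claim}\label{clm:scratch}
In $\Ot(kN)$ time one can compute:
\begin{enumerate}
\item the distances from all samples to all portals, the exceptional cells, and the classes;
\item a set of $\Ot(k)$ portals, called \emph{pivots}, that contains a member $p_C$ of every heavy class $C$;
\item for every pivot $p$, the function $\dist(\cdot,p)$ on the sources and its moments on all arcs;
\item for every two pivots $p,p'$, a maximizer and a minimizer of $\dist(\cdot,p)-\dist(\cdot,p')$.
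\end{enumerate}
\end{claim}
\begin{proof}
Compute a shortest path tree in $\Gamma$ from every sample. For an arc $B$ with endpoints $a,b$, we find $\mu_B(x)$ and $\dist(\mu_B(x),x)$ for all portals $x$, in increasing order of $\dist(a,x)$. If $x\in\{a,b\}$ then $\mu_B(x)=x$. Otherwise, let $y_a$ and $y_b$ be the parents of $x$ in the two trees. The edges $y_ax$ and $y_bx$ represent nonempty suffixes of $R_{a,x}$ and $R_{b,x}$, each inside a subpiece. If the two subpieces differ, the paths enter $x$ through different edges, so $\mu_B(x)=x$. If not, we find the first common vertex $z$ of the two suffixes, and $\dist(z,x)$, by Lemma~\ref{lem:static}. If $z\notin\{y_a,y_b\}$, the paths enter $z$ through different edges, so $\mu_B(x)=z$. Otherwise $z$ is an earlier portal on both paths, so $\mu_B(x)=\mu_B(z)$. This takes $\Ot(1)$ time per cell. The exceptional cells and the classes are then found by sorting.

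There are at most $k^2$ heavy classes, of total size at most $kN$, and each contains more than a $1/k$ fraction of the portals. So for any collection of heavy classes, some portal belongs to at least a $1/k$ fraction of them. The greedy hitting set algorithm therefore finds $O(k\log k)$ pivots in $\Ot(kN)$ time. Item 3 takes $\Ot(N)$ time per pivot by Claim~\ref{clm:sweep}. Item 4 takes $\Ot(k^3)$ time in total by Claims~\ref{clm:unimodal} and~\ref{clm:peak}.
\end{proof}

\subsection{Representing the distances}

Besides the output of Claim~\ref{clm:scratch}, we keep a set of \emph{stored} cells. A stored cell $(B,x)$ holds $\dist(i,x)$ for all $i\in B$, and the two moments of these values. For every arc $B$, source $i\in B$, and block $M$ of $\Gamma$, we keep an envelope $E(B,i,M)$ from Lemma~\ref{lem:envelope}. Its active rows are the rows $y$ for which $(B,y)$ is stored, with offsets $\dist(i,y)$. Since a portal appears in $\Ot(1)$ blocks, storing a cell whose values are known, or discarding a stored cell, takes $\Ot(k)$ time. Between deletions we maintain two invariants.
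\begin{description}
\item[(I1)] If $(B,x)$ is not stored, then $x$ belongs to a heavy class of $B$.
\item[(I2)] Every class of $B$ has at most $N/k$ members $x$ for which $(B,x)$ is stored.
\end{description}
By (I1) and~\eqref{eq:class}, the values of an unstored cell differ from those of a pivot by a known constant. So every distance from a source to a portal, and both moments of every cell, are available in $\Ot(1)$ time. This gives the first query of Lemma~\ref{lem:decremental}.

The next claim restores (I1). Its running time leaves no room to examine all of $\Gamma$ for each source.

\begin{claim}\label{clm:fill}
Suppose that the stored cells, the envelopes, and the output of Claim~\ref{clm:scratch} are up to date. For an arc $B$, let $F$ be the set of portals $x$ such that $(B,x)$ is not stored and $x$ is in no heavy class of $B$. One can compute $\dist(i,x)$ for all $i\in B$ and $x\in F$ in $\Ot(N+k|F|)$ time.
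\end{claim}
\begin{proof}
For every $i\in B$ and $x\in F$, we first compute the minimum $\lambda_i(x)$ of $\dist(i,y)+\len(yx)$ over the edges $yx$ of $\Gamma$ with $y\notin F$. For each such $y$, either $(B,y)$ is stored or $y$ is in a heavy class of $B$.

The stored cells are handled by querying $E(B,i,M)$ for the $\Ot(1)$ blocks $M$ in which $x$ is a column.

For the heavy classes, let $a$ be an endpoint of $B$. For every heavy class $C$ and every block with a row in $C$, build a temporary envelope whose active rows are those $y\in C$, with offsets $\dist(a,y)$. The classes of $B$ are disjoint, so this takes $\Ot(N)$ time. Now fix $x\in F$. In $\Ot(k)$ time we obtain, for every heavy class $C$, the minimum $\omega_C$ of $\dist(a,y)+\len(yx)$ over the edges $yx$ with $y\in C$. Classes with no such edge are ignored. By~\eqref{eq:class}, the contribution of $C$ to $\lambda_i(x)$ is
\[
\varphi_C(i)=\dist(i,p_C)-\dist(a,p_C)+\omega_C .
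\]
We compute the lower envelope of these at most $k$ functions over $B$, breaking ties by a fixed order of the classes. Each difference $\varphi_C-\varphi_{C'}$ is unimodal, so the winning classes never form the pattern $C,C',C,C'$ along $B$. Hence the lower envelope of any $j$ of the functions consists of at most $2j-1$ intervals. We know a maximizer and a minimizer of each difference, and they cut $B$ into at most three intervals on which it is monotone. So binary search finds where one function beats another in $\Ot(1)$ time. Two lower envelopes can therefore be merged in near-linear time, and divide and conquer gives $\min_C\varphi_C(i)$ for all $i\in B$ in $\Ot(k)$ time.

Finally, restrict the blocks of $\Gamma$ to the rows and columns in $F$. The nonempty restrictions have total size $\Ot(|F|)$ and are found in $\Ot(|F|)$ time. For each $i\in B$, apply Lemma~\ref{lem:fr} to them with the labels $\lambda_i$, setting $\lambda_i(i)=0$ if $i\in F$.

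Every value obtained is the length of a walk from $i$. Conversely, consider a shortest path in $\Gamma$ from $i$ to $x\in F$, and its longest suffix inside $F$. The first vertex $x'$ of this suffix is either $i$ or is entered from outside $F$. In both cases $\lambda_i(x')=\dist(i,x')$, so the value obtained for $x$ is $\dist(i,x)$.
\end{proof}

\subsection{Processing a deletion (proof of Lemma~\ref{lem:decremental})}

An edge $e=uv$ is deleted in four steps. The first refers to the graph before the deletion.
\begin{enumerate}
\item Compute the distances from all sources to $u$, their moments, and the distances from $v$ to all portals. For a portal $x$, let $I_x$ be the set of sources $i$ with $e\in R_{i,x}$. The function $g_x(i)=\dist(i,x)-\dist(i,u)$ is at most $\len(e)+\dist(v,x)$, with equality exactly on $I_x$. So we can test membership in $I_x$. Find a maximizer $i_x$ of $g_x$ by Claim~\ref{clm:peak}. Discard every stored cell $(B,x)$ such that $i_x\in B$, or an endpoint of $B$ is in $I_x$, or $(B,x)$ is exceptional.
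\item Make $e$ infinite and rebuild its subpiece $Q$. For the new blocks $M$ of $Q$, build the envelopes $E(B,i,M)$ from the cells that are still stored.
\item Apply Claim~\ref{clm:scratch}.
\item Apply Claim~\ref{clm:fill} to every arc, and store the computed cells.
\end{enumerate}
The data structure is initialized by Steps 3 and 4, starting with no stored cells.

\medskip\noindent
{\bf Correctness.}
We first show that the cells surviving Step 1 remain correct. Suppose $I_x$ meets an arc $B$ and contains neither of its endpoints. By Claim~\ref{clm:unimodal}, $I_x\subseteq B$. Being nonempty, $I_x$ is the set of maximizers of $g_x$, so $i_x\in B$. Hence if $(B,x)$ survives, no path $R_{i,x}$ with $i\in B$ uses $e$. These paths remain shortest after the deletion. The hypothesis of Claim~\ref{clm:fill} therefore holds in Step 4, and this step establishes (I1).

Invariant (I2) is trivial for a class that is not heavy. Let $C$ be a heavy class of $B$ after the deletion. Step 4 stores no cell of $C$, so all its stored cells survived Step 1. Before the deletion, they were regular (exceptional cells were discarded) and had the same merge vertex as now (their paths did not change). So they were stored cells of a single class, and by induction there are at most $N/k$ of them.

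\medskip\noindent
{\bf Complexity.}
The analysis rests on the following claim.

\begin{claim}\label{clm:discard}
A deletion discards at most $9N$ stored cells.
\end{claim}
\begin{proof}
For each portal $x$, at most two arcs contain $i_x$, at most two have exactly one endpoint in the cyclic interval $I_x$, and at most four give exceptional cells. This accounts for at most $8N$ cells. Any other discarded cell $(B,x)$ is regular, and the paths to $x$ from both endpoints $a,b$ of $B$ use $e$. Then $\mu_B(x)$ is the first common vertex of $R_{a,u}$ and $R_{b,u}$, which does not depend on $x$. So for each of the $k$ arcs, these cells belong to a single class. By (I2), there are at most $k\cdot N/k=N$ of them.
\end{proof}

There are at most $kN$ cells. By Claim~\ref{clm:discard}, the initialization and $T$ deletions store a cell at most $kN+9NT$ times. We charge $\Ot(k)$ time to each of these events, which covers computing the cell in Claim~\ref{clm:fill}, storing it, and later discarding it. The total charge is $\Ot(k^2N+T\cdot kN)$.

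The remaining work is $\Ot(kN)$ per deletion. Step 1 takes $\Ot(k)$ time per portal. Step 2 takes $\Ot(k^3)$ time for $Q$, and $\Ot(k^{3/2})$ time for each of the $O(k^2)$ pairs $(B,i)$, which is $\Ot(k^{7/2})=\Ot(kN)$. Step 3 takes $\Ot(kN)$ time, and the uncharged part of Step 4 takes $\Ot(N)$ time per arc. The space is $\Ot(k)$ per cell, or $\Ot(k^2N)$ in total. This proves Lemma~\ref{lem:decremental}.\qed

\section{From Boundary Distances to a Sketch of a Piece}\label{sec:sketch}

Let $H$ and $D$ be as in Lemma~\ref{lem:decremental}, and let $W$ be a set of at most $k$ further vertices, called \emph{terminals}. A \emph{sketch} is a partition of the distance matrix on $D\cup W$ into blocks of total size $\Ot(\sqrt r)=\Ot(k^2)$. We append the coordinates of Lemma~\ref{lem:faces} to the lengths of $H$ before initializing the data structure of Lemma~\ref{lem:decremental}.

\begin{lemma}\label{lem:sketch}
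Given the data structure of Lemma~\ref{lem:decremental} and any set $W$ of at most $k$ terminals, a sketch can be computed in $\Ot(r^{7/8})$ time.
\end{lemma}
\begin{proof}
The $D\times D$ part is given by Lemma~\ref{lem:faces} and the first query of Lemma~\ref{lem:decremental}. All other entries are computed explicitly by $k$ queries of the second kind, in $\Ot(kN)$ time. Each of the at most $k^2$ entries of $W\times W$ forms its own block. The part $W\times D$ is symmetric to $D\times W$, by reversing all edges. It remains to partition $S\times W$, where $S$ is the sequence of the $O(k^2)$ sources of one face, cut open at an arbitrary place.

For every pair $w,w'\in W$, find one maximizer and one minimizer of $\dist(\cdot,w)-\dist(\cdot,w')$, and call them the \emph{turning points} of the pair. This takes $\Ot(k^3)$ time, by Claim~\ref{clm:peak} or by scanning if $|S|\le k$. There are at most $k^2$ turning points, counted with multiplicity. The difference of a pair is monotone on every interval of $S$ that has none of its turning points in the interior.

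A \emph{task} is a pair $(I,U)$ of an interval of $S$ and a nonempty set of terminals. We begin with the task $(S,W)$. To process $(I,U)$, consider only the turning points of pairs within $U$, and let $\tau$ be the number of them in $I$. Scan $I$, and end the current subinterval as soon as it contains more than $|U|$ turning points. This gives at most $1+\tau/|U|$ subintervals, each with at most $|U|$ turning points in its interior.

For each subinterval $J$, form a graph on $U$ by joining the pairs that have a turning point in the interior of $J$. It has at most $|U|$ edges. By Tur\'an's bound, greedily taking vertices of minimum degree gives an independent set $U'$ with $|U'|\ge|U|/3$. Let $i$ and $j$ be the first and last sources of $J$, and sort the terminals $w\in U'$ by decreasing $\dist(j,w)-\dist(i,w)$. If $w$ precedes $w'$, then $\dist(\cdot,w)-\dist(\cdot,w')$ is monotone on $J$ and is at least as large at $j$ as at $i$. So it is nondecreasing on $J$, which is the Monge inequality. We output the block $J\times U'$ and, unless $U'=U$, create the task $(J,U\setminus U')$.

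The recursion has depth $O(\log k)$, and the intervals at each depth are disjoint. Let $A_d$ be the sum of $|U|$ over the tasks at depth $d$. The values $\tau$ of these tasks sum to at most $k^2$. So the sum of $|U|$ over their subintervals is at most $A_d+k^2$, and $A_{d+1}\le\frac23(A_d+k^2)$. As $A_0\le k$, we get $A_d\le 2k^2$ for all $d$. The blocks produced at each depth thus have total size at most $|S|+3k^2=O(k^2)$. Processing a task takes $\Ot(|I|+|U|^2)$ time, which sums to $\Ot(k^3)$.
\end{proof}

\section{Maintaining the Distance Oracle}\label{sec:oracle}

We can now prove our main result.

\begin{theorem}\label{thm:main}
Let $G$ be a directed graph on $n$ vertices with real edge lengths, undergoing edge insertions and deletions that keep it planar and free of negative cycles. There is a deterministic exact distance oracle for $G$ with $\Ot(n^{12/11})$ preprocessing time and space, $\Ot(n^{7/11})$ amortized update time, and $\Ot(n^{7/11})$ worst-case query time.

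If the lengths are nonnegative, then for every $1\le r\le n^{8/9}$ one can obtain $\Ot(nr^{1/8})$ preprocessing time and space, $\Ot(r^{7/8})$ amortized update time, and $\Ot(n/\sqrt r)$ worst-case query time.
\end{theorem}

We begin with the second statement.

\medskip\noindent
{\bf Phases.}
The updates are grouped into phases of $K=\lceil kn/r\rceil$ updates. At the start of a phase we embed the current graph, triangulate it with infinite edges, and compute the tree of Lemma~\ref{lem:division}. The \emph{current pieces} are initially those of the $r$-division. Each current piece $P$ keeps the data structure of Lemma~\ref{lem:decremental} for a normalized copy of $P$, with $D=\partial P$.

An edge inserted during the phase is put in a separate list, and its endpoints are \emph{marked} until the phase ends. The terminals of $P$ are the marked vertices of $P$ that are not in $\partial P$. As long as some current piece has more than $k$ terminals, we replace it by its two children in the tree. Leaves have constant size, so this process ends. We then build the data structures of the new pieces, with the edges deleted so far being infinite. A deleted edge is either removed from the list or deleted from the one current piece containing it. Every current piece keeps a sketch, which is recomputed whenever the piece is created, loses an edge, or gains a terminal.

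\medskip\noindent
{\bf Queries.}
Call a vertex a \emph{key} vertex if it is marked or is a boundary vertex of a current piece. Let $\Lambda$ be the graph on the key vertices formed by all the sketches and the listed edges, the latter as $1\times1$ blocks. Only the first two coordinates of the lengths are retained in $\Lambda$.

To answer a query $(u,v)$, take current pieces $P\ni u$ and $P'\ni v$. By the second query of Lemma~\ref{lem:decremental}, compute $\dist_P(u,y)$ for the key vertices $y$ of $P$, and $\dist_{P'}(x,v)$ for the key vertices $x$ of $P'$. One application of Lemma~\ref{lem:fr} then gives
\[
\min_{y,x}\ \bigl\{\dist_P(u,y)+\dist_\Lambda(y,x)+\dist_{P'}(x,v)\bigr\}.
\]
We return this value, or $\dist_P(u,v)$ if $P=P'$ and that is smaller. If there is no candidate, or the first coordinate of the answer is nonzero, we report that $v$ is unreachable.

\medskip\noindent
{\bf Correctness.}
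Every finite candidate is the length of a $u$-to-$v$ walk in $G$. Conversely, all edges incident to a non-key vertex belong to a single current piece. So cutting a shortest $u$-to-$v$ path at its key vertices leaves only listed edges and subpaths inside single pieces. If the path has a key vertex, the displayed minimum accounts for it. Otherwise it lies in $P=P'$.

\medskip\noindent
{\bf Complexity.}
At most $2K$ vertices are marked in a phase. The pieces at one depth of the tree have disjoint sets of non-boundary vertices, so at most $2K/k=O(n/r)$ of them are ever replaced. Hence only $\Ot(n/r)$ pieces are current at some time during the phase. Building their data structures and first sketches takes $\Ot((n/r)\cdot r^{9/8})=\Ot(nr^{1/8})$ time and space. Since $K\ge n/r^{3/4}$, this is $\Ot(r^{7/8})$ per update. Apart from that, an update causes at most one deletion in a piece and $O(1)$ recomputations of sketches. These take $\Ot(r^{7/8})$ amortized time by Lemmas~\ref{lem:decremental} and~\ref{lem:sketch}.

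The blocks of $\Lambda$ have total size $\Ot((n/r)\sqrt r+K)=\Ot(n/\sqrt r)$. A query therefore takes $\Ot(n/\sqrt r+r^{5/8})$ time, and the first term dominates when $r\le n^{8/9}$. This proves the second statement of the theorem.

\medskip\noindent
{\bf Negative lengths.}
At the start of a phase, compute a feasible price function in $\Ot(n)$ time~\cite{KMW}, and work with the reduced lengths throughout the phase. Now only listed edges can be negative. We maintain finite prices $\pi\le0$ on the key vertices, initially zero, such that $\pi(x)\le\pi(y)+\dist_G(y,x)$ for all key vertices $x,y$. Equivalently, the reduced length $\len(yx)+\pi(y)-\pi(x)$ of every edge of $\Lambda$ is nonnegative. Reducing lengths preserves the Monge inequality, so Lemma~\ref{lem:fr} still computes distances in $\Lambda$.

Deletions preserve the condition on $\pi$. An insertion of an edge $uv$ first creates new key vertices, by marking and by replacing pieces. To extend $\pi$ to them, apply Lemma~\ref{lem:fr} to the sketches alone, with the labels $\pi$ on old key vertices and $0$ on new ones. The resulting prices are feasible for all edges of the sketches. They agree with $\pi$ on the old key vertices, since $\pi\le0$ was feasible and the sketches are nonnegative. So they are also feasible for the old listed edges. Next, before listing $uv$, compute the distances from $v$ in $\Lambda$ and replace each $\pi(x)$ by
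\[
\min\{\pi(x),\ \pi(u)+\len(uv)+\dist_\Lambda(v,x)\}.
\]
The old edges remain feasible. As there is no negative cycle, $\pi(u)$ does not change, so $uv$ is feasible too.

This adds $\Ot(n/\sqrt r)$ time to an insertion. With $r=n^{8/11}$ we have $r^{7/8}=n/\sqrt r=n^{7/11}$ and $nr^{1/8}=n^{12/11}$, which completes the proof of Theorem~\ref{thm:main}.\qed

\appendix

\section{The Envelope Data Structure (proof of Lemma~\ref{lem:envelope})}\label{app:envelope}

Keep the indices of the active rows in a binary trie of logarithmic depth. The \emph{value} of a node at column $x$ is the minimum of $\omega(y)+M(y,x)$ over the active rows $y$ below it. By the Monge inequality, a row that is at least as good as a later row at some column is also at least as good at all earlier columns. So, at a node with two children, the columns where the left child attains the minimum form a prefix. The node stores the end of this prefix.

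The value of any node at any column is then found by a single descent. Activating or deactivating a row affects only its ancestors. We recompute their prefixes from the bottom up, each by a binary search that compares the values of the two children. Every operation takes $\Ot(1)$ time.\qed

\section{Proof of Lemma~\ref{lem:faces}}\label{app:faces}

Assign each vertex of $D$ to one corner of one of the faces. We treat each ordered pair of faces $f,f'$ separately. The rows are the vertices $u_1,\dots,u_m$ of $f$, and the columns are the vertices $v_1,\dots,v_{m'}$ of $f'$. We will give every entry a \emph{type}, computable in $\Ot(1)$ time, with three properties: there are at most three types; in each column, the rows split into a prefix of one type and a suffix of another; and every submatrix whose entries have a single type is Monge, possibly after reversing its columns.

These properties suffice. Find the split of each column by binary search, and decompose its two intervals into $O(\log m)$ canonical ranges of a balanced tree on the rows. For every canonical range and type, form a block from this range and all columns that use it with this type. The blocks partition the matrix, and each row and each column appears in $O(\log m)$ of them.

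\medskip\noindent
{\bf One face.}
If $f=f'$, list its vertices in cyclic order with $v_j=u_j$. The type of the entry $(i,j)$ records whether $i\le j$. Consider $i<i'$ and $j<j'$ in a submatrix of one type. The vertices $u_i,u_{i'},u_j,u_{j'}$ appear in this cyclic order (possibly with $i'=j$), so $R_{u_i,u_j}$ meets $R_{u_{i'},u_{j'}}$. Exchanging suffixes gives the Monge inequality with the columns reversed.

\medskip\noindent
{\bf Two faces.}
If $f\ne f'$, embed the graph on the sphere and remove a small disk from each of the two faces, leaving an annulus. Fix a simple dual path from $f$ to $f'$, and draw it as a curve $\gamma$ between the two boundary circles. Join the assigned corners to their circles by spokes that are disjoint from each other and from $\gamma$. Number both lists of vertices starting from $\gamma$, in the same direction around the annulus. The appended coordinate of an edge is $1$ if it crosses $\gamma$ in this direction, $-1$ if it crosses $\gamma$ in the opposite direction, and $0$ otherwise. The type $t(i,j)$ is this coordinate of $\dist(u_i,v_j)$.

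The universal cover of the annulus is an infinite strip, made of copies of the annulus cut along $\gamma$ and indexed by the integers. The copies of the $u_i$ are attached, in order, to one side of the strip, and the copies of the $v_j$ to the other. The lift of $R_{u_i,v_j}$ that starts in copy $c$ ends in copy $c+t(i,j)$.

Fix $j$. The paths $R_{u_i,v_j}$ form a tree, so its lifts are pairwise disjoint. Let $T_c$ be the lift containing copy $c$ of $v_j$. With its spokes, every lift connects the two sides of the strip. So for $c<c'$, all copies of row vertices in $T_c$ precede all those in $T_{c'}$. Copy $c$ of $u_i$ lies in $T_{c+t(i,j)}$. Applying this to copy $0$ of $u_1,\dots,u_m$, followed by copy $1$ of $u_1$, gives
\[
t(1,j)\le t(2,j)\le\dots\le t(m,j)\le t(1,j)+1 .
\]
Thus each column splits as required. Symmetrically, the types in one row differ by at most one, so there are at most three types overall.

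Finally, let $i<i'$ and $j<j'$, with all four entries of type $t$. The lifts of $R_{u_i,v_{j'}}$ and $R_{u_{i'},v_j}$ that start in copy $0$ both end in copy $t$. Their ends appear in opposite orders on the two sides of the strip, so they share a vertex. Exchanging suffixes gives
\[
\dist(u_i,v_j)+\dist(u_{i'},v_{j'})\le\dist(u_i,v_{j'})+\dist(u_{i'},v_j),
\]
which is the Monge inequality.\qed

\end{document}
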